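# A Łojasiewicz inequality through bubbling, and the conjectures of Simon–Lin and Topping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a gradient inequality for the Dirichlet energy of maps from a closed surface into a closed real-analytic manifold. It holds at every energy level, with no restriction on bubbling. It follows that the energies of harmonic maps form a discrete set, as conjectured by Simon and Lin, and that the body map at a finite-time singularity of harmonic map flow is continuous, as conjectured by Topping. We also show that the flow has a unique limit and unique concentration points at infinite time.

## 1. Introduction

Throughout, $\Sigma$ is a closed surface with a smooth metric. The target $N$ is a closed real-analytic Riemannian manifold, embedded analytically and isometrically in a Euclidean space. We write $E(u)=\frac12\int|\nabla u|^2$ for the energy and $\tau(u)$ for the tension field.

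A sequence of maps with bounded energy and bounded tension subconverges to a bubble tree, with no loss of energy and no necks. This is proved in [DT, QT, LW] for tension in $L^2$, by Li and Zhu [LZ] for $L^p$ with $p\ge 6/5$, and by Wang, Wei and Zhang [WWZ] for $p>1$. These results are qualitative and concern subsequences. When no bubbles form, Simon's inequality [Si] supplies quantitative control. We prove an inequality that holds near every bubble tree.

Let $\log_k$ be the $k$-fold iterated logarithm. For small $r>0$ put
$$\psi_k(r)=\frac1{\log_k(1/r)},\qquad \vartheta_k(r)=\frac1{\psi_k'(r)}=r\,\log\tfrac1r\cdots\log_{k-1}\tfrac1r\,\big(\log_k\tfrac1r\big)^2,$$
and set $\vartheta_k(0)=0$. Near $0$, the function $\vartheta_k$ is increasing and subadditive, $r\le\vartheta_k(r)\le\sqrt r$, and $\vartheta_{k+1}/\vartheta_k\to0$.

**Theorem A.** *For every $E_0\ge0$ there are $k\ge1$ and $\epsilon>0$ such that every smooth $u:\Sigma\to N$ with $|E(u)-E_0|<\epsilon$ satisfies*
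$$\vartheta_k\big(|E(u)-E_0|\big)\le\|\tau(u)\|_{L^2(\Sigma)}.$$

**Theorem B.** *The energies of harmonic maps $\Sigma\to N$ take only finitely many values in each bounded interval.*

For a smooth solution of the flow $u_t=\tau(u)$ on $\Sigma\times[0,T)$ with $T<\infty$, the maps $u(t)$ converge smoothly off a finite set to the *body map* $u(T)$ [St].

**Theorem C.** *The body map extends continuously to $\Sigma$. More precisely, in isothermal coordinates centred at a singular point, there are $p\in N$ and constants $C,k,r_0$ such that*
$$|u(x,t)-p|\le \frac{C}{\log_k(1/|x|)}\qquad\text{for } C\sqrt{T-t}\le|x|\le r_0. \tag{1.1}$$
*There are no necks: if $t_n\uparrow T$ and $(T-t_n)\|u_t(t_n)\|_{L^2}^2\to0$, then along a subsequence the decomposition (1.2) below holds in $L^\infty$, with $u_n=u(t_n)$ and $u_\infty=u(T)$.*

Such times $t_n$ exist because $\int_0^T\|u_t\|_{L^2}^2\,dt<\infty$.

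**Theorem D.** *A smooth solution on $\Sigma\times[t_0,\infty)$ satisfies $\int_{t_0}^\infty\|u_t\|_{L^2}\,dt<\infty$. As $t\to\infty$, it converges to a single harmonic map in $L^2$, weakly in $H^1$, and smoothly off a fixed finite set. Its energy measures also converge.*

Theorem D applies to every Struwe solution after its last singular time. We do not claim that the bubbles themselves are unique.

### Previous results

Theorem B was conjectured by Simon and by Lin [Li]; see [R2]. Simon's inequality excludes accumulation of energies when there is no bubbling. Rupflin treated a single bubble attached to a constant map at an unbranched point [R1]. She also treated the lowest possible accumulation level for spheres in generic three-manifolds [R2]. For maps $S^2\to S^2$, inequalities near general bubble trees are due to Topping [T2] and Waldron [W1].

Topping [T3] constructed a discontinuous body map with a smooth target and conjectured that analyticity rules this out. The conjecture was known in the following cases:

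- almost-holomorphic flows into certain Kähler targets (Song–Waldron [SW]);
- flows from $\mathbb R^2$ to $S^2$ (Waldron [W2]);
- general analytic targets when only one bubble forms at the singular point (Rupflin–Waldron–Woodward [RWW]).

Special cases of Theorem D are in [Si, T1, T2, R1, W1].

### Method

We reduce the energy near a bubble tree to a function of finitely many analytic parameters and of the neck lengths. This function need not be analytic at infinite length. Section 3 shows that it is built from functions with Gevrey expansions in $e^{-L/8}$ and $Le^{-L/8}$, like the Dulac map of a resonant saddle. Section 2 proves a gradient inequality of Kurdyka's type [K] for such functions. Section 4 carries out the reduction, and Section 5 gives the applications.

We use two standard facts.

**(F1) Small energy** [DT, St, SW]. Let $U'\Subset U$ be planar domains. If $E(u;U)$ is small, then for some constant vector $c$,
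$$\|u-c\|_{H^2(U')}\le C\big(\|\nabla u\|_{L^2(U)}+\|\tau(u)\|_{L^2(U)}\big).$$
If a solution of the flow has energy at most $e^2\le\epsilon_0$ on $D_r(x)$ throughout $[t-r^2,t]$, then $r|\nabla u|+r^2|u_t|\le Ce$ at $(x,t)$.

**(F2) Bubbling** [DT, QT, LW]; see also [P, T2]. Suppose $E(u_n)$ is bounded and $\|\tau(u_n)\|_{L^2}\to0$. A subsequence converges in $H^2_{\rm loc}$ off a finite set to a smooth harmonic map $u_\infty$. In isothermal coordinates near each point of that set,
$$u_n-u_\infty-\sum_i\Big[\omega_i\Big(\frac{\cdot-x_n^i}{r_n^i}\Big)-\omega_i(\infty)\Big]\longrightarrow0 \tag{1.2}$$
in $H^1\cap L^\infty$. Here the $\omega_i$ are finitely many harmonic spheres, and $r_n^i\to0$. Any two bubbles separate in scale or in position. The statement is local in the domain.

## 2. A gradient inequality for Dulac functions

Let $B$ be a real Banach space. A *Dulac curve* in $B$ is a holomorphic map
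$$\xi:\{\operatorname{Re}L>L_0,\ |\operatorname{Im}L|<c\operatorname{Re}L\}\to B_{\mathbb C},$$
real for real $L$, with the following property. There are $\xi_{jl}\in B$ with $\|\xi_{jl}\|\le C(j+1)^{Cj}$ such that
$$\Big\|\xi(L)-\sum_{j=1}^n\sum_{l=0}^j\xi_{jl}L^le^{-jL/8}\Big\|\le C2^{-n}\qquad\text{for } 2\le n\le e^{c\operatorname{Re}L}. \tag{2.1}$$
In particular, $\xi$ and each of its derivatives are $O(e^{-L/10})$ for large real $L$.

**Theorem 2.1.** *Let $\xi_i$ be Dulac curves in $B_i$. Let $\Phi$ be a real-analytic function near $0\in\mathbb R^d\times B_1\times\dots\times B_m$ with $\Phi(0)=0$. Put*
$$F(z,L)=\Phi\big(z,\xi_1(L_1),\dots,\xi_m(L_m)\big),\qquad \mathcal DF=|\partial_zF|+\sum_iL_i^2|\partial_{L_i}F|.$$
*There is $k$ such that $\vartheta_k(|F|)\le\mathcal DF$ for all small real $z$ and all large real $L_i$.*

No inequality of power type holds in this class. For $F=e^{-L}(zL-1)$, along $z=1/(L-1)$, one has $\mathcal DF\sim F\log^2(1/F)$.

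Starting from a sequence of counterexamples, we construct curves through them along which $F$ changes much faster than $z$ and $1/L_i$. Three ideas are borrowed. Adjoining one element at a time to a valued field follows [DMM]. Lowering the order by a Tirschnhaus shift, that is, by killing the subleading coefficient, is standard in resolution of singularities [BM]. The use of Phragmén–Lindelöf for Dulac expansions is due to Ilyashenko [I].

### 2.1. Scales and systems

We work in an ultrapower over a nonprincipal ultrafilter on $\mathbb N$. Elements of ${}^*\mathbb R$ are sequences of real numbers, and internal functions are sequences of functions, modulo the ultrafilter. We use transfer and countable saturation. Banach spaces, analytic maps between them, and the constants in estimates are standard.

For numbers, $a\prec b$ means that $a/b$ is infinitesimal, and $a\preceq b$ that it is finite. We write $a\asymp b$ if $a\preceq b\preceq a$, and $a\approx b$ if $a-b$ is infinitesimal. A finite-dimensional $\mathbb Q$-subspace of ${}^*\mathbb R$ has finitely many classes under $\asymp$.

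Let $S$ be the set of $s\in{}^*\mathbb C$ at finite distance from the ray ${}^*[0,\infty)$. A *function* is the restriction to $S$ of an internal holomorphic map that is real on the ray. For functions, $f=O(g)$ and $f=o(g)$ mean that $\|f(s)\|/|g(s)|$ is finite, respectively infinitesimal, at every $s\in S$. Such bounds are automatically uniform on internal subsets of $S$.

For a scalar function $\lambda$ with $\lambda(0)$ positive and infinite, put
$$\Theta_k(\lambda)=\frac{(\log_k\lambda)'}{(\log_k\lambda)^2}\Big|_{s=0}.$$

A *scale* is a finite-dimensional $\mathbb Q$-space $\mathcal L$ of scalar functions, ordered by value at $0$, with distinguished positive elements $\lambda_1,\dots,\lambda_p$. Writing $\eta=\lambda_1'/\lambda_1^2$, we require the following.

- **(L1)** We have $1\prec\lambda_1(0)\prec\dots\prec\lambda_p(0)$, and
$$\operatorname{Re}\lambda_i'>0,\qquad\lambda_p'=1,\qquad\lambda_i'=o(\lambda_{i+1}'),\qquad\lambda_{i+1}'/\lambda_{i+1}=O(\lambda_i').$$
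- **(L2)** Each nonzero $\lambda\in\mathcal L$ is of one of two kinds. Either it is constant with $1\prec\lambda\prec\lambda_1(0)$, or there are $i$ and $r\in\mathbb R\setminus\{0\}$ with $\lambda(0)/\lambda_i(0)\approx r$ and $\lambda'/\lambda_i'\approx r$ on $S$.
- **(L3)** For each $i$ and all large standard $k$, we have $\eta(0)\preceq\Theta_k(\lambda_i)$.

Apply the Schwarz lemma to $\lambda_i'$ on discs of arbitrary standard radius. It gives
$$\lambda_i'(s)/\lambda_i'(s_0)\approx1\qquad\text{if } s_0\ge0\text{ and } s-s_0\text{ is finite}. \tag{2.2}$$
Thus $\lambda_i$ has positive infinite real part and finite imaginary part on $S$. Integration gives $\lambda_i=o(\lambda_{i+1})$, and also $\lambda/\lambda_i\approx r$ on $S$ in (L2). From (L1) we get $\lambda_i'=O(\lambda_i^{p+1}\eta)$. Hence, for every positive $\lambda\in\mathcal L$,
$$e^{-\lambda}=o(1),\qquad(e^{-\lambda})'=o(\eta),\qquad 1/\eta=O(\lambda_p^{p+1}). \tag{2.3}$$

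A *system* consists of a scale and, for each real Banach space $B$, a set $V(B)$ of $B$-valued functions with these properties.

- **(V1)** Each $f\in V(B)$ is infinitely close on $S$ to a vector $\operatorname{st}f\in B$, and $f'=o(\eta)$. For $0\le\lambda\in\mathcal L$, we have $e^{-\lambda}\in V(\mathbb R)$.
- **(V2)** If $f_i\in V(B_i)$ and $\Psi$ is a $B$-valued analytic map near $(\operatorname{st}f_1,\dots,\operatorname{st}f_j)$, then $\Psi(f_1,\dots,f_j)\in V(B)$.
- **(V3)** Each nonzero $f\in V(B)$ equals $e^{-\lambda}g$ with $\lambda\in\mathcal L$, $g\in V(B)$ and $\operatorname{st}g\ne0$.

Then $K=\{e^\lambda g:\lambda\in\mathcal L,\ g\in V(\mathbb R)\}$ is a field. The elements of $K$ that are finite at $0$ are exactly those of $V(\mathbb R)$. We call $g\in V(\mathbb R)$ a *unit* if $\operatorname{st}g\ne0$.

Let $\mathcal O_\rho(B)$ be the Banach space of series $\sum g_jX^j$ with $\sum\|g_j\|\rho^j<\infty$.

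### 2.2. Adjoining numbers

**Lemma 2.2.** *Let $V$ be a system with scale $\mathcal L$.*

*(a) If $\widetilde{\mathcal L}=\mathcal L\oplus\mathbb Q\lambda$ is a scale with the same $\lambda_1$, then $V$ extends to a system with scale $\widetilde{\mathcal L}$.*

*(b) (Restart.) Let $a\succ\lambda_p(0)$ be positive. Replace every function in $V$ and $\mathcal L$ by its value at $0$. The result extends to a system with scale $\mathcal L(0)\oplus\mathbb Q\lambda$, whose only distinguished element is $\lambda=a+s$. This also applies to the initial data $\mathcal L=0$, $V(B)=B$, with any positive infinite $a$.*

*Proof.* In (b), the new space is clearly a scale, and the constant functions still satisfy (V1)–(V3). We treat both cases together.

Let $\widetilde V(B)$ consist of all functions
$$f=\Psi(f_0,e^{-\nu_1},\dots,e^{-\nu_j}),$$
with $f_0$ in $V$, $\Psi$ analytic, and $0<\nu_i\in\widetilde{\mathcal L}\setminus\mathcal L$. Property (V2) is clear, and (V1) follows from (2.3).

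To prove (V3), choose integers $n>0$ and $k_i\neq0$ with $\nu_i\in k_i\lambda/n+\mathcal L$. Let $\nu_\pm$ be the least $\nu_i/|k_i|$ with $\pm k_i>0$, and put $X_\pm=e^{-\nu_\pm}$. Omit a sign that does not occur. Each $e^{-\nu_i}$ is an element of $V(\mathbb R)$ times a power of $X_+$ or $X_-$. Also $X_+X_-$ is an infinitesimal element of $V(\mathbb R)$. Collecting its powers in the Taylor series gives
$$f=g_+(X_+)+X_-g_-(X_-),\qquad g_\pm\in V(\mathcal O_\rho(B)).$$

If $g_\pm\ne0$, then (V3) gives
$$g_\pm=e^{-\mu}\Big(\sum_{j<d}g_jX^j+X^dh(X)\Big),\qquad \operatorname{st}h(0)\ne0.$$
Apply (V3) to each nonzero $g_j$ as well. This writes $f$ as a finite sum $\sum_je^{-\sigma_j}h_j$, with $\operatorname{st}h_j\ne0$ and $\sigma_j\in j\lambda/n+\mathcal L$. The $\sigma_j$ are distinct. Factoring out the exponential of the least one proves (V3). ∎

**Lemma 2.3.** *Let $y_0\in{}^*\mathbb R$ satisfy $|y_0|\le e^{C\lambda_p(0)}$. The system has an extension, with the same first and last distinguished elements, whose field contains a function $y$ such that*
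$$|y(0)-y_0|\le e^{-n\lambda_p(0)}\quad\text{for every standard } n.$$

*Proof.* Assume that no element of $K$ works. Then $\log|y_0-a(0)|\preceq\lambda_p(0)$ for all $a\in K$.

*Case 1: for some $a\in K$, the number $\ell=\log|y_0-a(0)|$ is at infinite distance from $\mathcal L(0)$.*

Choose a positive $\ell_0\in\pm\ell+\mathcal L(0)$ of least order of magnitude. By minimality,
$$|q\ell_0+\mu(0)|\asymp\ell_0+|\mu(0)|\qquad(q\in\mathbb Q\setminus\{0\},\ \mu\in\mathcal L). \tag{2.4}$$
Define a function $\lambda$ with $\lambda(0)=\ell_0$ as follows.

- If $\ell_0\prec\lambda_1(0)$, let $\lambda$ be constant.
- If $\ell_0\asymp\lambda_i(0)$, let $\lambda=\ell_0\lambda_i/\lambda_i(0)$.
- If $\lambda_i(0)\prec\ell_0\prec\lambda_{i+1}(0)$, use saturation to choose a positive infinite $A$ with $A\lambda_i'=o(\lambda_{i+1}')$ and $A\lambda_i(0)\le\ell_0/2$. Let $\lambda=A\lambda_i+\sigma\lambda_{i+1}$, where the positive infinitesimal $\sigma$ is fixed by $\lambda(0)=\ell_0$. Insert $\lambda$ among the distinguished elements.

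In the third case, (L1) persists because
$$\lambda'/\lambda=O\big(|\lambda_i'/\lambda_i|+|\lambda_{i+1}'/\lambda_{i+1}|\big).$$
At $s=0$ we also have $\lambda'/\lambda\ge\frac12\lambda_{i+1}'/\lambda_{i+1}$. Hence $\Theta_k(\lambda)\ge\frac12\Theta_k(\lambda_{i+1})$, which gives (L3). In all three cases, (2.4) gives (L2).

Apply Lemma 2.2(a). Take $y=a\pm e^\nu$, where $\nu\in\widetilde{\mathcal L}$ has $\nu(0)=\ell$.

*Case 2: for every $a\in K$ there is $c\in K^\times$ with $(y_0-a(0))/c(0)\approx1$.*

Call $(a,c)\in K\times K^\times$ a *chart* if $(y_0-a(0))/c(0)\approx0$. Charts exist. We seek a function $y$ with $y(0)=y_0$ such that, in every chart, $Y=(y-a)/c$ satisfies
$$Y=o(1),\qquad Y'=o(\eta). \tag{2.5}$$
For two charts with $c_2(0)\preceq c_1(0)$, we have
$$Y_1=\alpha+\gamma Y_2,\qquad\alpha,\gamma\in V(\mathbb R),\quad\operatorname{st}\alpha=0. \tag{2.6}$$
Thus (2.5) can be met in finitely many charts by making $Y$ constant in the smallest one.

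Since $\mathcal L$ is countable, (2.6) also shows that countably many charts suffice. In each chart, we require for every standard $n$ that $Y$ be holomorphic within distance $n$ of the ray, with $|Y|\le1/n$ and $|Y'|\le|\eta|/n$ there. These are countably many internal conditions, so saturation gives $y$.

Let $\widetilde V(B)$ consist of the functions $g(Y)$, where $Y$ comes from a chart and $g\in V(\mathcal O_\rho(B))$ for some $\rho>0$. By (2.5) and (2.6), properties (V1) and (V2) hold.

For (V3), we may assume $\operatorname{st}g\ne0$. We use induction on its order of vanishing $d$ at $0$. The case $d=0$ is clear. For $d\ge1$, choose a bounded linear functional $\phi$ that is nonzero on the $d$-th coefficient of $\operatorname{st}g$. The analytic implicit function theorem and (V2) give an infinitesimal $a\in V(\mathbb R)$ with $\phi(g^{(d-1)}(a))=0$. By the hypothesis of Case 2,
$$Y-a=c(1+Y_1),$$
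where $c\in K^\times$ is infinitesimal and $Y_1$ comes from a chart.

Use (V3) in $V(\mathcal O_2(B))$ to write $g(a+cX)=e^{-\lambda}G(X)$ with $P=\operatorname{st}G\ne0$. The $j$-th coefficient of $g(a+cX)$ is $O(c^j)$, and the $d$-th has size $\asymp|c|^d$. So $P$ is a polynomial of degree at most $d$. Its coefficient $P_d$ is a multiple of the $d$-th coefficient of $\operatorname{st}g$, and $\phi(P_{d-1})=0$.

It follows that $P\ne P_d(X-1)^d$. Thus $P$ vanishes to order less than $d$ at $1$, and the induction hypothesis applies to $G(1+Y_1)$. ∎

### 2.3. Adjoining Dulac curves

If $t=ue^\nu\in K$, with $u$ a unit and $\nu$ nonconstant, then (V1) and (L2) give
$$t'/t=(1+o(1))\nu'. \tag{2.7}$$

**Lemma 2.4.** *Let $t=t_1,t_2,\dots,t_r\in K$. Suppose that:*

- *$t=ue^\nu$ with $u$ a unit and $\nu$ nonconstant;*
- *$t(0)$ is positive, $t(0)\succ\lambda_p(0)$, and $t'$ is infinite on $S$;*
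- *the ratios $t_j/t$ are units whose standard parts $c_j$ are linearly independent over $\mathbb Q$.*

*After precomposition with a map $S\to S$ fixing $0$, the system extends to one with scale $\widetilde{\mathcal L}=\mathcal L\oplus\bigoplus_j\mathbb Qt_j$ and last distinguished element $t$. The extension contains $\xi(L)$ for every Dulac curve $\xi$ and every positive $L\in K\cap(\widetilde{\mathcal L}\setminus\mathcal L)$.*

*Proof.* **Step 1: the new scale.** By (2.7), $t'/t=(1+o(1))a\lambda_i'$ for some $i$ and some real $a>0$. Hence $t-t(0)$ maps the ray increasingly onto itself. By (2.2), $t'(s)/t'(s_0)\approx1$ whenever $s\approx s_0\ge0$.

For each standard $R$, the disc of radius $2R/t'(s_0)$ about $s_0$ is therefore mapped injectively onto a set containing the disc of radius $R$ about $t(s_0)$. The local inverses agree on the ray. They define a function $\varphi:S\to S$ with $t\circ\varphi=t(0)+s$. The derivative $\varphi'$ is infinitesimal and has infinitesimal argument.

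Precompose everything with $\varphi$, and set $\lambda_{p+1}=t$. Properties (V1)–(V3) are preserved, and (L1) holds by (2.2) and (2.7). Since $(t_j/t)'=o(\eta)=o(t'/t)$, we have $t_j'\approx c_j$, which gives (L2). Finally,
$$\Theta_{k+1}(t)=\Theta_k(\log t)\asymp\Theta_k(\lambda_i),$$
which gives (L3).

**Step 2: the new functions.** Put $T=\operatorname{Re}t$. Call a quantity *tiny* if it is $O(\exp(-e^{\epsilon T}))$ for some standard $\epsilon>0$. A *fast monomial* is a function $e^{-\lambda}$ with $0<\lambda\in\widetilde{\mathcal L}\setminus\mathcal L$. It is $O(e^{-cT})$ for some standard $c>0$.

Let $\mathcal G_a(B)$ be the Banach space of formal series $g=\sum g_\alpha X^\alpha$, in a given finite number of variables, with norm
$$\sup_\alpha\|g_\alpha\|(|\alpha|+1)^{-a|\alpha|}.$$
Write $g^{[n]}$ for the truncation to degree at most $n$. For $g\in V(\mathcal G_a(B))$ and a tuple $\mu$ of fast monomials, write $f\sim g(\mu)$ if
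$$f-g^{[n]}(\mu)\ \text{ is tiny},\qquad n=\lfloor e^{\epsilon T}\rfloor,$$
for every sufficiently small standard $\epsilon>0$. Let $\widetilde V(B)$ be the set of functions having such an expansion.

For small $\epsilon$, the terms of any degree $j\le n$ have total size at most $Ce^{-cjT}$. Thus terms with degree between $e^{\epsilon'T}$ and $n$ may be kept or discarded freely. In particular, an expansion remains valid after substituting
$$\mu_i=a_i\tilde\mu^{\beta_i},\qquad a_i\in V(\mathbb R),\quad\beta_i\ne0, \tag{2.8}$$
where $\tilde\mu$ is another tuple of fast monomials. The substituted series depends analytically on $(g,a_i)$, with values in some $\mathcal G_b$.

Now let $L$ be as in the statement. Both $e^{-L/8}$ and $Le^{-L/8}$ are units times fast monomials, so (2.1) shows that $\xi(L)$ lies in $\widetilde V$.

**Step 3: (V1) and (V2).** We have $f-g_0=O(e^{-cT})$. Cauchy's estimate and (2.3), applied to the new scale, give (V1).

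For (V2), combine the arguments into a single $f\sim g(\mu)$. Let $\Psi$ be bounded and holomorphic on a ball about $\operatorname{st}g_0$. For a large standard $b$, all $h$ in a complex neighbourhood of $\operatorname{st}g$, and all $n\ge1$, the polynomial $h^{[n]}$ maps the polydisc of radius $(n+1)^{-b}$ into that ball.

Cauchy's estimates show that the formal composition $h\mapsto\Psi\circ h$ is bounded into $\mathcal G_b$. It is holomorphic coefficientwise, hence holomorphic. They also give
$$\|\Psi(h^{[n]}(X))-(\Psi\circ h)^{[n]}(X)\|\le C2^{-n}$$
on the polydisc of half the radius. Therefore $\Psi(f)\sim(\Psi\circ g)(\mu)$.

**Step 4: (V3).** Let $f\sim g(\mu)$. Write $\mathbf t=(t_j)$, $\mathbf c=(c_j)$, and $\mu_i=e^{-q_i\cdot\mathbf t-\nu_i}$, with $\nu_i\in\mathcal L$ and $q_i\cdot\mathbf c>0$.

The finitely many $q_i$ lie in a rational simplicial cone whose generators are in the open half-space $q\cdot\mathbf c>0$. After scaling the generators $e_1,\dots,e_r$, every $q_i$ is a nonnegative integer combination of them. Choose $\nu_*\in\mathcal L$ with $\nu_*\ge0$ and $\nu_*+\nu_i\ge0$ for all $i$. By (2.8), we may replace $\mu$ by the tuple $(e^{-e_j\cdot\mathbf t+\nu_*})_j$. Distinct multi-indices now have distinct weights
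$$w(\alpha)=\sum_j\alpha_j\,e_j\cdot\mathbf c.$$

Suppose first that $g=0$. Then $f$ is tiny. In the variable $\zeta=e^{\epsilon s}$, it is holomorphic and bounded by $Ce^{-|\zeta|}$ on the half-plane $\operatorname{Re}\zeta>1$. By Phragmén–Lindelöf and transfer, $f=0$.

Suppose that $g\ne0$. By (V3) for $V(\mathcal G_a(B))$, some coefficient $g_\alpha$ with *standard* index is nonzero. Choose such an $\alpha$ of least weight, and write $g_\alpha=e^{-\lambda}h$ with $\operatorname{st}h\ne0$. Fix a standard $m$ such that every multi-index of degree $m$ has weight greater than $w(\alpha)$. Assign each monomial of degree at least $m$ to a divisor of degree $m$. This gives a finite sum
$$g=g_\alpha X^\alpha+\sum_{w(\beta)>w(\alpha)}X^\beta R_\beta(X),\qquad R_\beta\in V(\mathcal G_b(B)).$$
A tiny quantity remains tiny after division by $e^{-\lambda}\mu^\alpha$. Hence
$$e^\lambda\mu^{-\alpha}f\sim h+\sum_\beta(e^\lambda\mu^{\beta-\alpha})R_\beta(\mu).$$
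Each $e^\lambda\mu^{\beta-\alpha}$ is a fast monomial. The left side therefore lies in $\widetilde V(B)$ and has standard part $\operatorname{st}h\ne0$. ∎

### 2.4. Proof of Theorem 2.1

Suppose the theorem fails. A diagonal sequence gives a point $(z,L)$, with $z$ infinitesimal and all $L_j$ positive infinite, at which $F\ne0$ and
$$\mathcal DF\prec\vartheta_k(|F|)\qquad\text{for every standard } k. \tag{2.9}$$
This property survives changes of size $O(F^2)$ in $F$ and $\mathcal DF$. Put $\Lambda=\log(1/|F|)$. Since the $\xi_j$ and their derivatives decay exponentially, we may replace each $L_j$ by $\min(L_j,30\Lambda)$.

Consider the $\mathbb Q$-span of $\Lambda,L_1,\dots,L_m$ modulo finite numbers, filtered by order of magnitude. Lifting bases of the successive quotients gives positive infinite numbers $t_{il}$ with these properties:

- $t_{il}\asymp t_{i1}$ and $t_{i1}\prec t_{i+1,1}$;
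- for each $i$, the standard parts of the $t_{il}/t_{i1}$ are linearly independent over $\mathbb Q$;
- each $L_j$ is, up to a finite error, a rational combination of those $t_{il}$ with $t_{il}\preceq L_j$.

The last class is that of $\Lambda$.

We process the classes in increasing order. If $i=1$, or if $\log t_{i1}\succ\lambda_p(0)$, apply Lemma 2.2(b) with $a=\log t_{i1}$ and put $t=e^{a+s}$. Otherwise, use Lemma 2.3 to adjoin a function $t$ with $t(0)\approx t_{i1}$. In either case, adjoin the remaining $t_{il}$ by Lemma 2.3, with infinitesimal errors.

The hypotheses of Lemma 2.4 now hold. This is immediate after a restart. Otherwise, the previous stage left $\lambda_p=u_0e^{\nu_0}\in K$ with $\nu_0$ positive and nonconstant. Writing $t=ue^\nu$, we have $\nu>\nu_0$. Thus $\nu$ is nonconstant and $\nu_0'=O(\nu')$. By (2.7), $t/\lambda_p=O(t')$, so $t'$ is infinite.

Apply Lemma 2.4. For each $L_j$ in this class, the corresponding rational combination is a function $L_j^0\in K\cap\widetilde{\mathcal L}$, and $\zeta_j=L_j-L_j^0(0)$ is finite. Choose a standard $\rho>|\zeta_j|+1$. Directly from (2.1), the map $L\mapsto\xi_j(L+\cdot)$ is a Dulac curve in $\mathcal O_\rho(B_j)$. So the new system contains $\xi_j(L_j^0+\cdot)$. Later extensions, precompositions and restarts preserve this fact.

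After the last class, $\lambda_p(0)\asymp\Lambda$. Adjoin the $\zeta_j$ and the coordinates of $z$ by Lemma 2.3. The errors are smaller than every standard power of $|F|$. They preserve (2.9), because $F$ has bounded first and second derivatives in the variables $z$ and $1/L_j$.

We now have functions $z(s)$ and $L_j(s)=L_j^0(s)+\zeta_j(s)$ such that $z$, $1/L_j$ and $f=F(z,L)$ belong to the system. By (V3), $f=ue^{-\lambda}$ with $\lambda(0)\asymp\lambda_p(0)$. Hence $|f'(0)|\asymp|f(0)|$, by (2.7) and (L2). The chain rule, (V1) and (L3) give, at $s=0$,
$$|f|\asymp|f'|\preceq\eta\,\mathcal DF\preceq\Theta_k(\lambda_p)\,\mathcal DF\asymp\frac{|f|}{\vartheta_{k+1}(|f|)}\,\mathcal DF.$$
This contradicts (2.9). ∎

## 3. Harmonic necks are Dulac curves

Fix analytic coordinates centred at a point of $N$, with metric $g_N$ and Christoffel symbols $\Gamma$. On $[0,L]\times S^1$, with $L$ large, put $\partial=\partial_t+i\partial_\theta$ and $\bar\partial=\partial_t-i\partial_\theta$. The harmonic map equation is
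$$\Delta u=Q(u):=-\Gamma(u)(\partial u,\bar\partial u).$$

Let $u^0(t)$ be the angular mean of $u$, and let $u^\perp=u-u^0$. Put $d(t)=\min(t,L-t)$ and $Z_t=[t,t+1]\times S^1$. For $0<\kappa<1$, define
$$\|f\|_\kappa=\sup_te^{\kappa d(t)}\|f\|_{L^2(Z_t)},\qquad\|u\|_{X_\kappa}=|u^0(L/2)|+\|\nabla u\|_\kappa+\|\nabla^2u\|_\kappa.$$
The second norm controls $\|u\|_\infty$ and $\|\nabla u\|_{L^2}$. Uniformly in $L$,
$$\|u\|_{X_\kappa}\le C\Big(\|\Delta u\|_\kappa+\sum_{t=0,L}\|u^\perp(t)\|_{H^{3/2}}+|u^0(L/2)|+e^{\kappa L/2}|u^0_t(L/2)|\Big), \tag{3.1}$$
and the linear problem with these data is uniquely solvable. For the mean, this follows by integrating from $L/2$. For a Fourier mode $\nu\ne0$, the Dirichlet Green function is bounded by $e^{-|\nu||t-t'|}/(2|\nu|)$. This gives the weighted $L^2$ bound on $u^\perp$, and local elliptic estimates give the rest.

Put $x=e^{-L/8}$ and $X=X_{1/5}$. Define the *data* of $u$ by
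$$h(u)=\big(u^\perp(0),\,u^\perp(L),\,u^0(L/2),\,x^{-1}u^0_t(L/2)\big).$$
They lie in $\mathcal H=(H^{3/2}_\perp)^2\times(\mathbb R^{\dim N})^2$, where $\perp$ denotes mean zero.

We have $xe^{L/10}\le1$. Since $H^1\subset L^4$, the map $Q$ is holomorphic near $0\in X$, with $\|Q(u)\|_{1/5}\le C\|u\|_X^2$. The contraction principle gives a unique small solution $W_L(h)\in X$ with data $h$. It is holomorphic in $h$ on a ball independent of $L$. For small $u\in X$,
$$\|u-W_L(h)\|_X\le C\big(\|\Delta u-Q(u)\|_{1/5}+\|h(u)-h\|\big). \tag{3.2}$$

Let $J=[\frac12,1]\times S^1$. With $W=W_L(h)$, define
$$\Xi_L(h)=\Big(W|_J,\ \ W(L-\cdot,\cdot)|_J,\ \ E\big(W;[1,L-1]\times S^1\big)\Big)\in H^2(J)^2\times\mathbb R.$$

**Proposition 3.1.** *Let $B$ be the space of bounded holomorphic maps from a sufficiently small ball in $\mathcal H_{\mathbb C}$ to $(H^2(J)^2\times\mathbb R)_{\mathbb C}$ that are real on real data. Then $\Xi_L=\Xi_\infty+\xi(L)$, where $\xi$ is a Dulac curve in $B$. The first two components of $\Xi_\infty$ are holomorphic with values in $H^3(J)$.*

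*Proof.* **Step 1: complex lengths.** Fix a smooth nondecreasing $\chi$ on $[0,1]$ that vanishes on $[0,\frac14]$ and satisfies $\chi(1-r)=1-\chi(r)$. For large real $\ell$ and $|L-\ell|<c\ell$, pose the problem on the contour
$$t=t'+(L-\ell)\chi(t'/\ell),\qquad0\le t'\le\ell.$$
In the norms for length $\ell$, this is a holomorphic perturbation of size $O(c)$. Also $|x|e^{\ell/10}\le1$. For small $c$, the construction above and (3.2) remain valid, with holomorphic dependence on $L$.

For real $L$ near $\ell$ we recover the original solution, by uniqueness. The identity theorem now extends $\Xi_L$ to a sector. From now on take $\ell=\operatorname{Re}L$, so that $\operatorname{Re}t=t'$ and $|t|\le|L|$.

**Step 2: spaces of series.** For $a\in\mathbb Z$, put $\varepsilon_a(\sigma)=e^{-a\sigma}$ if $a\ge0$, and $\varepsilon_a(\sigma)=e^{a(L-\sigma)}$ if $a<0$. Set
$$e_{ab}=\varepsilon_a(t-i\theta)\,\varepsilon_b(t+i\theta).$$
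We have $\varepsilon_a\varepsilon_{a'}=\varepsilon_{a+a'}$, except that an extra factor $x^{8\min(|a|,|a'|)}$ appears when $aa'<0$. For a polynomial $P(t)$,
$$\partial(Pe_{ab})=\big((\partial_t-2a)P\big)e_{ab},\qquad\bar\partial(Pe_{ab})=\big((\partial_t-2b)P\big)e_{ab}.$$
Regard the monomials $x^jt^kL^le_{ab}$ as independent symbols obeying these rules.

Fix $n\ge2$; all constants below are independent of $n$. Write $\langle a\rangle=1+|a|$. For $\alpha,\beta\in\{0,1\}$, let $\mathcal F_{\alpha\beta}$ be the weighted $\ell^1$ space on the monomials with
$$D:=k+l+\alpha1_{a=0}+\beta1_{b=0}\le j,$$
the weight being
$$n^{D-j}\langle a\rangle^{3/4-\alpha}\langle b\rangle^{3/4-\beta}.$$

Multiplication $\mathcal F_{\alpha\beta}\times\mathcal F_{\alpha'\beta'}\to\mathcal F_{\alpha+\alpha',\beta+\beta'}$ has norm at most one, whenever the sums of indices are at most one. Indeed,
$$\langle a+a'\rangle\le\langle a\rangle\langle a'\rangle,\qquad \langle a+a'\rangle^{-1/4}\le\langle a\rangle^{-1/4}\langle a'\rangle^{3/4}.$$
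Moreover $D-j$ is subadditive, since a cancellation $a+a'=0$ with $a\ne0$ raises $j$ by at least $8$.

**Step 3: the formal linear problem.** Let $f\in\mathcal F_{11}$ have degree at most $n$ in $x$, and let $h=(\phi_0,\phi_1,p,q)$. We construct a series $u=\mathcal S(h,f)$ with $\Delta u=f$ and data $h$, such that
$$\|u\|_{00}+\|\partial u\|_{10}+\|\bar\partial u\|_{01}\le C(\|h\|+\|f\|_{11}). \tag{3.3}$$

Give $t^k$ the weight $n^k$. On polynomials of degree at most $n$, the operator $\partial_t$ has norm at most one. So for $a\ne0$, the inverse $(\partial_t-2a)^{-1}$ has norm at most $1/|a|$ and does not raise the degree. For $a=0$, use $\int_0^t$ instead. It raises the degree by one and has norm at most $n$, which is exactly what the indicators in $D$ allow. Applying $(\partial_t-2a)^{-1}(\partial_t-2b)^{-1}$ in each mode gives a particular solution $P$ satisfying (3.3).

We next correct the data. Write $a^\pm=\max(\pm a,0)$. At $t=0$, $L$ and $L/2$, the function $e_{ab}$ equals $e^{i(a-b)\theta}$ times, respectively,
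$$x^{8(a^-+b^-)},\qquad x^{8(a^++b^+)},\qquad x^{4(|a|+|b|)}. \tag{3.4}$$
Thus the boundary values of $P$ are bounded in the $\ell^1$ norm in which $x^jL^le^{i\nu\theta}$ has weight $n^{l-j}\langle\nu\rangle^{3/4}$. So are $\phi_0,\phi_1\in H^{3/2}$, by Cauchy–Schwarz.

Correct a frequency $\nu\ne0$ with the harmonic functions $e_{\nu0}$ and $e_{0,-\nu}$. Up to ordering, their matrix of boundary values is
$$\begin{pmatrix}1&x^{8|\nu|}\\x^{8|\nu|}&1\end{pmatrix}.$$
Its inverse is uniformly bounded, since $x$ has norm $1/n\le\frac12$.

Correct the mean with $c_0+c_1(t-L/2)$, where
$$c_0=p-P^0(L/2),\qquad c_1=xq-(\partial P)^0(L/2).$$
Only modes with $a=b$ contribute. The series $c_1$ is bounded in both $\mathcal F_{10}$ and $\mathcal F_{01}$. For $a=0$ this follows from the bound on $\partial P$, and for $a\ne0$ from the factor $x^{8|a|}$ in (3.4). This proves (3.3).

**Step 4: the formal nonlinear problem.** Let $[n]$ denote truncation in $x$. By Step 2, $Q$ is holomorphic from a ball in the norm (3.3) to $\mathcal F_{11}$, and it vanishes to second order. The contraction principle solves
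$$f=Q(\mathcal S(h,f))^{[n]}$$
holomorphically in $h$, on a ball independent of $n$. Put $W^n=\mathcal S(h,f)$.

The formulas defining $\mathcal S$ do not involve $n$ and do not lower powers of $x$. By uniqueness, the coefficient of $x^j$ in $W^n$ is the same for any two values $n\ge\max(j,2)$. This holds first for $h$ near $0$, and then on the whole ball by holomorphy.

**Step 5: evaluation.** Suppose $n\le e^{\ell/50}$. For large $\ell$,
$$\varrho:=n|Lx|\le e^{-\ell/10}.$$
On the contour we have
$$|x^jt^kL^l|\le\varrho^jn^{D-j},\qquad |e_{ab}|\le e^{-(|a|+|b|)d(t')}.$$
Hence $\|e_{ab}\|_{1/5}\le C\langle a\rangle^{-1/4}\langle b\rangle^{-1/4}$ for $(a,b)\ne(0,0)$. Also $\|e_{00}\|_{1/5}\le C/\varrho$, and $e_{00}$ occurs in $\mathcal F_{11}$ only with $j\ge2$.

Evaluation is therefore bounded from $\mathcal F_{11}$ to the space with norm $\|\cdot\|_{1/5}$. On terms with $j>n$ it has norm at most $C\varrho^n$. Series in $\mathcal F_{00}$ converge uniformly on the closed cylinder. Those in the other spaces converge locally uniformly in its interior. Thus evaluation respects products and derivatives.

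The evaluated $W^n$ is continuous, solves $\Delta W^n=f$, and has data $h$. By uniqueness in each Fourier mode, it is the solution of this linear problem in $X$. So $\|W^n\|_X\le C\|h\|$ and $\|\Delta W^n-Q(W^n)\|_{1/5}\le C\varrho^n$. By (3.2),
$$\|W_L(h)-W^n\|_X\le C\varrho^n. \tag{3.5}$$

**Step 6: the expansion.** On $J$,
$$e_{ab}=x^{8(a^-+b^-)}e^{-(a+b)t+i(a-b)\theta},$$
and the last exponential has $H^3$ norm at most $C2^{8(a^-+b^-)}$. Therefore
$$W^n|_J=\sum_{l\le j}w_{jl}x^jL^l,\qquad\sum n^{l-j}\|w_{jl}\|_{H^3}\le C. \tag{3.6}$$

The energy density $\frac12g_N(W^n)(\partial W^n,\bar\partial W^n)$ is bounded in $\mathcal F_{11}$. Truncating it at degree $n$ changes its integral by $O(\varrho^n)$. Integrate the truncation over $[1,L/2]\times S^1$. Only modes $Pe_{aa}$ contribute, with primitives $\big((\partial_t-2a)^{-1}P\big)e_{aa}$. By the bounds in Step 3, their values at $1$ and $L/2$ give a scalar series satisfying (3.6). Reflection $t\mapsto L-t$ treats the other half of the cylinder.

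In these series, the coefficients with $j\le n$ are holomorphic in $h$ and independent of $n$. Taking $n=\max(j,2)$ bounds them by $C(j+1)^j$. The terms with $j>n$ contribute $O(\varrho^n)$. Together with (3.5), this proves (2.1), with $\Xi_\infty$ equal to the constant term. The coefficients are real on real data, by uniqueness of asymptotic expansions. The $H^3$ assertion follows from (3.6). ∎

## 4. Proof of Theorem A

Suppose the theorem fails. There are maps $u_n$ with $E(u_n)\to E_0$ such that, for every $k$ and all large $n$,
$$\delta_n:=\|\tau(u_n)\|_{L^2}<\vartheta_k(|E(u_n)-E_0|). \tag{4.1}$$
In particular $\delta_n\to0$. We pass to subsequences freely and often omit $n$.

### Step 1: thick part and necks

Apply (F2). Change the metric conformally so that it is Euclidean in a chart around each concentration point. This changes $L^2$ norms of tension fields by bounded factors.

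Arrange the bubbles in a rooted tree, inserting a constant map wherever a cluster splits, as in [P]. The root is $\Sigma$, with centre $0$ and radius $1$ in each chart. Every other vertex $i$ has a centre $x_n^i$, a radius $r_n^i$ and a parent $i^-$. These satisfy
$$r_n^i/r_n^{i^-}\to0,\qquad (x_n^i-x_n^{i^-})/r_n^{i^-}=a_i+b_{i,n},\qquad b_{i,n}\to0,$$
where the $a_i$ are distinct for children of the same vertex. At each vertex, the rescaled maps converge in $H^2_{\rm loc}$, away from these points, to a smooth harmonic map.

For small $\rho$, the $i$-th *neck* is $[0,L_{i,n}]\times S^1$, parametrized by
$$x_n^i+\rho\, r_n^{i^-}e^{-t}(\cos\theta,\sin\theta),\qquad e^{L_{i,n}}=\rho^2r_n^{i^-}/r_n^i.$$
By (1.2), the energy and oscillation of $u_n$ on the neck tend to zero as $n\to\infty$ and then $\rho\to0$. Choose coordinates on $N$ centred at the limiting point. Given $\epsilon>0$, (F1) lets us fix $\rho$ so that $\|u_n\|_{H^2(Z_t)}\le\epsilon$ along every neck for large $n$.

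The *thick part* $\Sigma_0$ is a fixed disjoint union. Take $\Sigma$ for the root and the disc $D_{e/\rho}$ for each other vertex, and remove $D_{\rho/e}(a_i)$ for each child $i$. Thus $\Sigma_0$ overlaps each neck in the collars $0\le t\le1$ and $L-1\le t\le L$.

To account for the moving centres, put $\Psi_b(y)=y+\sum_i\chi_i(y)b_i$. Here $\chi_i=1$ on $D_\rho(a_i)$ and is supported in $D_{2\rho}(a_i)$. Let $g_b$ be the pullback of the metric by $\Psi_b$. Gluing the necks to $(\Sigma_0,g_{b_n})$ recovers $\Sigma$ conformally. The maps $v_n:\Sigma_0\to N$ induced by $u_n$ converge in $H^2$ to a smooth harmonic map $v_\infty$.

### Step 2: the neck data are small

On a neck, $\Delta u=Q(u)+\tau$, with $\|\tau\|_{L^2(Z_t)}\le Ce^{-t}\delta$. Put
$$H_u(t)=\frac12\int_{S^1}\big(|u_t|^2-|u_\theta|^2\big)\,d\theta,$$
where the norms use $g_N$. We use the Pohozaev identity, as in [LW, LZ], on the whole disc bounded by this circle. It gives
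$$|H_u(t)|=\Big|\int\tau(u)\cdot\big((x-x_n^i)\cdot\nabla u\big)\,dx\Big|\le Ce^{-t}\delta. \tag{4.2}$$

Let $A=u_t^0(L/2)$ and $\tilde u=u-A(t-L/2)$. We have $\|Q(u)\|_{L^2(Z_t)}\le C\epsilon\|\nabla u\|_{H^1(Z_t)}$. Apply (3.1) with $\kappa=\frac12$ and absorb the small term. For $\delta\le\epsilon^2$, this gives
$$\|\tilde u\|_{X_{1/2}}\le C\epsilon\big(1+|A|e^{L/4}\big).$$
Thus $\|\nabla\tilde u\|_{L^2(Z_{L/2})}\le C\epsilon(e^{-L/4}+|A|)$. Integrating (4.2) over this middle segment gives
$$|A|\le C\epsilon(e^{-L/4}+|A|)+C\delta^{1/2}e^{-L/4}.$$
For small $\epsilon$ we conclude that $|A|\le C\epsilon e^{-L/4}$.

Hence $\|u\|_X+\|h(u)\|\le C\epsilon$. Fix $\epsilon$ so small that Section 3 applies, with $h(u)$ in half of the ball of Proposition 3.1. By (3.2),
$$\|u-W_L(h(u))\|_X\le C\delta. \tag{4.3}$$

### Step 3: finite-dimensional reduction

Consider unknowns $y=(v,(p_i,q_i)_i)$, where $v\in H^2(\Sigma_0,N)$ is near $v_\infty$. Use the analytic chart $v=\pi_N(v_\infty+\zeta)$, where $\zeta\in H^2(v_\infty^*TN)$ and $\pi_N$ is the nearest-point projection.

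Let $h_i(y)\in\mathcal H$ consist of the traces of $v^\perp$ at the two ends of the $i$-th neck, together with $p_i$ and $q_i$. The maps $u_n$ determine points $y_n$ for which $h_i(y_n)$ are their neck data. Along a subsequence, $y_n\to y_\infty$.

Let $B_i$, $\Xi_{i,\infty}$ and $\xi_i$ be given by Proposition 3.1. For small $\beta=(\beta_i)\in\prod B_i$, write
$$(w_i,\mathcal E_i)=(\Xi_{i,\infty}+\beta_i)(h_i(y)).$$
Here $w_i$ is defined on the union $J_i$ of the two half-collars adjacent to $\partial\Sigma_0$. Define
$$\mathcal P(y,b,\beta)=\big(\tau_{g_b}(v),\ (v|_{J_i}-w_i)_i\big)\in L^2(\Sigma_0)\times\prod_iH^2(J_i),$$
taking the differences in the coordinates of each neck. This map is analytic, since $H^2$ is a Banach algebra.

Put $\beta_n=(\xi_i(L_{i,n}))_i$. By (4.3),
$$\|\mathcal P(y_n,b_n,\beta_n)\|\le C\delta_n.$$
In particular $\mathcal P(y_\infty,0,0)=0$.

Let $\mathcal A=D_y\mathcal P(y_\infty,0,0)$. Its first component is the Jacobi operator $\mathcal J$. Interior elliptic estimates give
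$$\|\zeta\|_{H^2(\Sigma_0)}\le C\Big(\|\mathcal J\zeta\|_{L^2}+\sum_i\|\zeta\|_{H^2(J_i)}+\|\zeta\|_{H^1}\Big).$$
The derivatives $D_yw_i$ at this point are compact, by the $H^3$ assertion of Proposition 3.1. Thus $\mathcal A$ has closed range and a finite-dimensional kernel $Z$.

Let $\Pi$ and $\pi_Z$ be the orthogonal projections onto the range and onto $Z$. The analytic inverse function theorem solves
$$\Pi\mathcal P(y,b,\beta)=0,\qquad\pi_Z(y-y_\infty)=z$$
by an analytic map $y(z,b,\beta)$. With $z_n=\pi_Z(y_n-y_\infty)\to0$, it also gives
$$\|y_n-y(z_n,b_n,\beta_n)\|\le C\delta_n. \tag{4.4}$$

For $y=y(z,b,\beta)$, define $U_0:\Sigma_0\to N$ to be $v$ outside the $J_i$, and $(1-\chi)v+\chi w_i$ on $J_i$. The fixed cutoff $\chi$ equals one near $\partial\Sigma_0$ and vanishes near the other boundary circles of $J_i$. Put
$$\Phi(z,b,\beta)=E_{g_b}(U_0)+\sum_i\mathcal E_i-E_0,\qquad F(z,b,L)=\Phi\big(z,b,(\xi_i(L_i))_i\big).$$
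Both $U_0\in H^2$ and $\Phi$ are analytic in $(z,b,\beta)$.

When $\beta_i=\xi_i(L_i)$, the map $U_0$ fits together with the harmonic maps $W_i=W_{L_i}(h_i(y))$ on $[1,L_i-1]\times S^1$. They form an $H^2$ map $U$ on the glued surface, and $F=E(U)-E_0$.

### Step 4: comparison

Evaluate at $(z_n,b_n,L_n)$. By (3.2), (4.3) and (4.4),
$$\|U_0-v_n\|_{H^2}+\sum_i\|W_i-u_n\|_X+\|\tau_{g_b}(U_0)\|_{L^2}\le C\delta. \tag{4.5}$$

In the ambient Euclidean space,
$$E(u)-E(U)=-\int\Delta U\cdot(u-U)+\frac12\int|\nabla(u-U)|^2.$$
The tangential part of $\Delta U$ has $L^1$ norm $O(\delta)$, and $\|u-U\|_\infty\le C\delta$. The normal part is $O(|\nabla U|^2)$, while the normal part of $u-U$ is $O(|u-U|^2)$. Therefore
$$|E(u_n)-E_0-F|\le C\delta^2. \tag{4.6}$$
Letting $n\to\infty$ shows that $\Phi(0)=0$.

Now vary $(z,b,L)$. The boundary terms from $\Sigma_0$ and from the necks cancel, because $U_0=W_i$ near $\partial\Sigma_0$. What remains is
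$$\dot F=-\int_{\Sigma_0}\tau_{g_b}(U_0)\cdot\dot U_0+(\partial_bE_{g_b})(U_0)\,\dot b-\sum_iH_{W_i}\dot L_i.$$
Here $H_{W_i}$ is independent of $t$, since $W_i$ is harmonic. We estimate the three terms.

By (4.5) and the decay of $\xi_i'$, the first term is bounded by
$$C\delta\Big(|\dot z|+|\dot b|+\sum_ie^{-L_i/10}|\dot L_i|\Big).$$

In the second term, replacing $U_0$ by $v_n$ costs $O(\delta|\dot b|)$. Consider a variation of one $b_i$. The diffeomorphism $\Psi_{b_n}\circ\Psi_b^{-1}$ extends across the corresponding hole as a translation, which preserves the energy inside the hole. So $(\partial_{b_i}E_{g_b})(v_n)$ is the variation of the total energy of $u_n$ along a bounded vector field on $\Sigma$. It is at most $C\|\tau(u_n)\|_{L^2}\|\nabla u_n\|_{L^2}\le C\delta$.

For the third term, compare $H_{W_i}$ with $H_u$ on the middle segment. There both gradients are $O(e^{-L_i/10})$ in $L^2$, their difference is $O(\delta e^{-L_i/10})$, and the maps differ by $O(\delta)$. With (4.2), this gives $|H_{W_i}|\le C\delta e^{-L_i/5}$.

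Thus $\mathcal DF\le C\delta_n$, where the analytic variables are $(z,b)$. Theorem 2.1 and (4.6) give, for some $k$,
$$\vartheta_k(|E(u_n)-E_0|)\le\vartheta_k(|F|)+\vartheta_k(C\delta_n^2)\le C\delta_n.$$
Since $\vartheta_{k+1}/\vartheta_k\to0$, this contradicts (4.1) for $k+1$. ∎

## 5. Applications

### Proof of Theorem B

By Theorem A, every $E_0\ge0$ has a punctured neighbourhood containing no energy of a harmonic map. So the set of these energies has no accumulation point. ∎

### Proof of Theorem D

Let $E(u(t))\downarrow E_0$. If the limit is attained, the flow is eventually stationary. Otherwise, for large $t$, Theorem A gives
$$-\frac d{dt}\psi_k(E-E_0)=\frac{\|u_t\|_{L^2}^2}{\vartheta_k(E-E_0)}\ge\|u_t\|_{L^2}.$$
The flow therefore has finite length in $L^2$. It converges in $L^2$ and weakly in $H^1$. The limit is harmonic, by (F2) along times at which the tension tends to zero.

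For $\phi\in C^1(\Sigma)$,
$$\Big|\frac d{dt}\int\phi|\nabla u|^2\Big|\le C_\phi\big(\|u_t\|_{L^2}^2+\|u_t\|_{L^2}\big).$$
The right side is integrable, so the energy measures converge. By (F1) and parabolic regularity, the maps converge smoothly off the finitely many atoms of the limit measure with mass at least $\epsilon_0$. ∎

### Proof of Theorem C

Steps 1 and 2 follow the Gaussian-weighted approach of [W2, RWW]. Since our inequality is not of power type, we then prove continuity directly.

**Step 1: monotonicity.** Write the metric as $\sigma|dx|^2$ with $\sigma(0)=1$. Let $\chi$ be a cutoff supported in the chart and equal to one near $0$. Put
$$R=\sqrt{T-t}=e^{-s/2},\qquad w(y,s)=u(Ry,t),\qquad G=e^{-|y|^2/4}\chi(Ry),$$
$$\mathcal T=\tau(w)-\tfrac12y\cdot\nabla w,\qquad I=\tfrac12\int|\nabla w|^2G,\qquad\delta^2=\int|\mathcal T|^2G+R^2.$$

The flow equation gives $\mathcal T-w_s=(\sigma-1)R^2u_t$. Let $D^2=-\frac d{ds}E(u)=R^2\|u_t\|_{L^2}^2$. Since $|\sigma-1|\le CR|y|$,
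$$\int|\mathcal T-w_s|^2G\le CR^2D^2.$$
Terms containing derivatives of $\chi$ carry a factor $e^{-c/R^2}$. Integration by parts therefore gives
$$I'\le-\tfrac12\int|\mathcal T|^2G+CR^2(1+D^2).$$

For large $C_1$, the quantity $I+C_1R^2(1+E(u))$ decreases to a limit $E_0\ge0$. Let $f$ be this quantity minus $E_0$. Then
$$f>0,\qquad f'\le-\tfrac12\delta^2. \tag{5.1}$$

**Step 2: the gradient inequality.** Another integration by parts gives
$$\int\mathcal T\cdot(y\cdot\nabla w)\,G=-\tfrac14\int|y|^2|\nabla w|^2G+O(R^2).$$
By Cauchy–Schwarz,
$$\int\big(|y|^2|\nabla w|^2+|\tau(w)|^2\big)G\le C\delta^2. \tag{5.2}$$

If $\delta$ is small, (F1) shows that $w$ is within $C\delta$ of a point of $N$ in $H^2(D_3\setminus D_2)$. Interpolate to that point on the annulus and project to $N$. This gives a smooth map $\hat w:S^2=\mathbb R^2\cup\{\infty\}\to N$, equal to $w$ on $D_2$ and constant outside $D_3$. By (5.2) and the inequality $1-e^{-|y|^2/4}\le|y|^2$,
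$$\|\tau(\hat w)\|_{L^2(S^2)}\le C\delta,\qquad|E(\hat w)-E_0-f|\le C\delta^2.$$
Theorem A on $S^2$ now gives, for large $s$,
$$\vartheta_k(f)\le C\delta. \tag{5.3}$$
This inequality is trivial when $\delta$ is not small.

**Step 3: summability.** Put $t_j=T-4^{-j}$, $s_j=j\log4$, $f_j=f(s_j)$ and $d_j=(f_j-f_{j+1})^{1/2}$. By (5.1) and (5.3),
$$\int_{s_j}^{s_{j+1}}\delta^2\,ds\le2d_j^2,\qquad\vartheta_k(f_{j+1})\le Cd_j.$$
They also give $f'\le-cf^2$, so $f_j\le C/j$. Since $\psi_k$ is concave,
$$2d_{j+1}-d_j\le\frac{d_{j+1}^2}{d_j}\le C\big(\psi_k(f_{j+1})-\psi_k(f_{j+2})\big).$$
Summing, we obtain for large $m$
$$\sum_{j\ge m}d_j\le2d_m+C\psi_k(f_{m+1})\le\frac C{\log_km}. \tag{5.4}$$

**Step 4: continuity.** For a large constant $M$, put
$$A_j=\{M2^{-j}\le|x|\le M2^{1-j}\},\qquad e_j=\sup_{t_j\le t<T}\|\nabla u(t)\|_{L^2(A_j)}.$$
Let $A_j^*=A_{j-1}\cup A_j\cup A_{j+1}$. Choose a cutoff $\phi$ supported in $A_j^*$ and equal to one on $A_j$, with $|\nabla\phi|\le C2^j/M$. The local energy inequality gives
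$$\frac d{dt}\int\phi^2|\nabla u|^2\le\frac{C4^j}{M^2}\int_{A_j^*}|\nabla u|^2,$$
with $C$ independent of $M$.

On $[t_{j-1},t_{j+1}]$, the last integral is at most $C_M\delta^2$, by (5.2). After $t_{j+1}$, it is at most $e_{j-1}^2+e_j^2+e_{j+1}^2$. Integrate from a time in $[t_{j-1},t_j]$ at which $\delta\le Cd_{j-1}$. We obtain
$$e_j^2\le C_M(d_{j-1}^2+d_j^2)+CM^{-2}(e_{j-1}^2+e_j^2+e_{j+1}^2).$$
Fix $M$ so large that
$$e_j\le C(d_{j-1}+d_j)+\tfrac1{10}(e_{j-1}+e_{j+1}).$$

The $e_j$ are bounded. Summing over finite ranges and using (5.4) shows that $\sum e_j<\infty$. The tails $S_m=\sum_{j\ge m}e_j$ then satisfy $S_m\le C/\log_km+\frac19S_{m-1}$. Hence $S_m\le C/\log_km$.

By (F1), for large $j$ the oscillation of $u$ on $Q_j=A_j\times[t_{j+2},T)$ is at most $C(e_{j-1}+e_j+e_{j+1})$. Consecutive sets $Q_j$ intersect. So there is $p\in N$ with
$$|u-p|\le C/\log_kj\qquad\text{on }Q_j.$$
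Near the singular point, the $Q_j$ cover the region $|x|\ge8M\sqrt{T-t}$. This proves (1.1), with $k+1$ in place of $k$. Letting $t\to T$ proves that $u(T)$ is continuous.

**Step 5: no necks.** Let $t_n$ now be the sequence in the statement, and put $R_n=\sqrt{T-t_n}$. The maps $u(R_n\,\cdot\,,t_n)$ have tension tending to zero in $L^2(D_{10M})$, so (F2) applies to them.

By Step 4, they converge uniformly to $p$ on $|y|>8M$, where no bubble can therefore form. Their harmonic limit is analytic and equals $p$ on an open set, so it is constant. Also $u(R_n\,\cdot\,,T)\to p$ uniformly on $D_{9M}$. This proves the required decomposition on $|x|\le9MR_n$.

On $9MR_n\le|x|\le r_0$, every bubble term tends uniformly to zero. So does $u(t_n)-u(T)$, by Step 4 and smooth convergence away from the singular point. ∎
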